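\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\renewcommand{\k}{\Bbbk}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QGr}{QGr}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{PROP}{Proposition}
\newtheorem{COR}{Corollary}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

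\subjclass[2020]{Primary 16E65, 16S38; Secondary 14A22, 14E05, 16S40, 34M55}
\keywords{Artin-Schelter Gorenstein algebra, Auslander property, dualising complex, smash product, flop, Painlev\'e equation}

\begin{document}

\title[Artin-Schelter Gorenstein algebras and the Auslander property]{Artin-Schelter Gorenstein Algebras without the Auslander Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noetherian connected graded domain is constructed which is Artin-Schelter Gorenstein and is not Auslander-Gorenstein. Hence a rigid dualising complex need not have the Auslander property, which answers a question of Yekutieli and Zhang. The domain has finite Gelfand-Kirillov dimension, it is not strongly noetherian, and it has a point module with nonzero second local cohomology. It is built from a subalgebra of the smash product $\k(q,p,t)\sharp\k\mathbb Z$, where $\mathbb Z$ acts by a B\"acklund transformation of the second Painlev\'e equation. On a suitable threefold this transformation is a flop. The associated derived equivalence yields both the duality and the failure of the Auslander property.
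\end{abstract}

\maketitle

\section*{Introduction}

Noncommutative algebra has two standard substitutes for the Gorenstein property. That of Artin and Schelter only involves the trivial module, besides finite injective dimension. It is the one-sided form of Calabi-Yau duality: the skew Calabi-Yau connected graded algebras are exactly the Artin-Schelter regular ones (\cite[Lemma 1.2]{RRZ}). It is also inherited by smash products with large classes of Hopf algebras, as proved by Reyes, Rogalski and Zhang (\cite{RRZ}) and by Le Meur (\cite{LM}). That of Auslander involves all finitely generated modules, and much of the structure theory rests on it. For instance, it provides an exact dimension function and, for connected graded algebras, an artinian self-injective ring of fractions (see \cite{Le} and \cite{YZ}).

Levasseur proved in 1992 that the second property implies the first one for noetherian connected graded algebras (\cite[Theorem 6.3]{Le}). The converse has been an open problem since then. A positive answer would make the structure theory a consequence of duality alone. Yekutieli and Zhang asked, more generally, whether every rigid dualising complex has the Auslander property (\cite[Introduction]{YZ}). The purpose of this article is to answer both questions in the negative.

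Here are the conditions under discussion. Let $B$ be a connected graded algebra over a field $\k$, noetherian on both sides.
\begin{itemize}
\item $B$ is \emph{Artin-Schelter Gorenstein} in dimension $d$ if, on both sides, it has injective dimension $d$ and $\Ext^i_B(\k,B)$ is one dimensional for $i=d$ and zero for $i\neq d$.
\item A dualising complex $\omega^\bullet$ over $B$ (see \cite{Ye}) has the \emph{Auslander property} if $\Ext^j_B(N,\omega^\bullet)=0$ whenever $j<i$ and $N$ is a submodule of $\Ext^i_{B^{\mathrm{op}}}(M,\omega^\bullet)$ for some finitely generated left module $M$, and if the same holds with left and right exchanged.
\item $B$ is \emph{Auslander-Gorenstein} if it has finite injective dimension on both sides and the dualising complex $B$ has the Auslander property.
\end{itemize}

The counterexample is a coordinate ring of a threefold, twisted by a birational map $\sigma$ which flops one rational curve. Informally, its right modules and its left modules live on two models of the threefold which differ by the flops of a whole $\sigma$-orbit of curves. Flops are derived equivalences, so that duality survives. However, they take certain points to complexes supported on curves, so that duality does not respect the dimension of supports.

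From now on, $\k$ is an algebraically closed field of characteristic zero containing an element $s$ which is transcendental over $\mathbb Q$. For instance, $\k=\mathbb C$. The element $s$ is fixed.

\section{Main results and structure of the article}

The main result is the following.

\begin{THM}[\ref{gor}]\label{thm1}
There exists a noetherian connected graded $\k$-algebra $R$ with the following properties.
\begin{enumerate}
\item $R$ is a domain with finite Gelfand-Kirillov dimension, and it is Artin-Schelter Gorenstein in dimension $5$.
\item There are finitely generated graded $R$-modules $N'\subseteq N$ such that
\[
\Ext^i_R(N,R)\neq0\iff i=4,\qquad \Ext^i_R(N',R)\neq0\iff i=2\,.
\]
\end{enumerate}
In particular, $R$ is not Auslander-Gorenstein.
\end{THM}

By (2), $R$ is not Cohen-Macaulay for the Gelfand-Kirillov dimension, nor for any other exact dimension function. Noetherian connected graded Artin-Schelter Gorenstein algebras were previously shown to be Auslander-Gorenstein in the following cases, among others:
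\begin{itemize}
\item in \cite{Le}, for the regular algebras of dimension $3$ generated in degree $1$, and in \cite{TV}, for the Sklyanin algebras;
\item in \cite{SZ}, for algebras with a polynomial identity;
\item in \cite{Zh} and \cite{YZ}, for algebras which have enough normal elements or are fully bounded.
\end{itemize}
Like any noetherian Artin-Schelter Gorenstein algebra, $R$ satisfies the condition on $\Ext^*_{R^e}(R,R^e)$ required of a skew Calabi-Yau algebra (see \cite[Section 8]{VdB}). Its global dimension is infinite. Hence Theorem~\ref{thm1} does not settle the corresponding question for Artin-Schelter regular algebras, nor the one for Hopf algebras (see \cite{Br}).

The algebra $R$ is deduced from a subalgebra $A$ of a smash product $\k(q,p,t)\sharp\k\mathbb Z$, which is defined in \ref{defA} together with a two-sided ideal $I$.

\begin{THM}[\ref{noeth}, \ref{dual}, \ref{modules}]\label{thm2}
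The algebra $A$ is a noetherian connected graded domain with finite Gelfand-Kirillov dimension. It satisfies the condition $\chi$ of Artin and Zhang. It has a balanced, and hence rigid, dualising complex, which is isomorphic to $I[4]$ as a complex of right modules. This dualising complex does not have the Auslander property.
\end{THM}

The definition of $A$ imitates that of the twisted homogeneous coordinate rings of \cite{AV} and \cite{Ke}, with a birational map in place of an automorphism. Its closest precursors are the na\"ive blowup algebras (\cite{KRS}, see also \cite{NS} for the associated towers of blowups) and the algebras of Rogalski and Sierra (\cite{RS}), which are twisted by birational maps of surfaces. Those algebras are noetherian but fail $\chi$. The idea of deducing the noetherian property from that of ``cohomology modules'' is taken from \cite{RS}.

Recall that an algebra is \emph{strongly noetherian} if it stays noetherian after tensoring with any commutative noetherian $\k$-algebra. The examples show that duality implies neither this property nor the analogue of Grothendieck's vanishing theorem.

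\begin{COR}[\ref{cons}]\label{cor1}
Neither $A$ nor $R$ is strongly noetherian. Each of them has a point module $P$ such that $H^2_\m(P)\neq0$, although $P$ has Gelfand-Kirillov dimension $1$.
\end{COR}

The field $\k(q,p,t)$ is the function field of a projective threefold $X$, on which the iterates of $\sigma$ flop pairwise disjoint curves $C_m$ ($m\in\mathbb Z$). The proof that $A$ is noetherian depends on the following statement, which is an instance of what Sierra calls critical transversality (\cite{Si}).

\begin{PROP}[\ref{trans}]\label{prop1}
Any curve in $X$ meets only finitely many of the curves $C_m$.
\end{PROP}

Section~\ref{s:basic} fixes the conventions and states the main results quoted from the literature. Section~\ref{s:three} constructs $X$ and $\sigma$. Section~\ref{s:trans} proves Proposition~\ref{prop1} by means of a height inequality. Section~\ref{s:alg} defines $A$ and proves that it is noetherian. Section~\ref{s:dual} computes its dualising complex. Section~\ref{s:appl} finishes the proof of Theorem~\ref{thm2} and derives Theorem~\ref{thm1} and Corollary~\ref{cor1}. An index of notation precedes the references.

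\section{Basic definitions and conventions}\label{s:basic}

\subsection{Conventions on notation}

Modules are right modules unless otherwise stated. For a connected graded algebra $B$, the ideal $B_{\geqslant1}$ is denoted by $\m$, the category of graded modules by $\Gr B$, and its quotient by the $\m$-torsion modules by $\QGr B$. The image of $M$ in the quotient is $\overline M$, the graded $\k$-dual of $M$ is $M^*$, and $M(1)_n=M_{n+1}$. The spaces $\Ext_B$ are graded, whereas $\Hom$ without subscript denotes the morphisms of a derived category.

The bounded derived category of coherent sheaves on a variety $Y$ is $\DD^b(Y)$, and $\HH^i$ denotes the cohomology sheaves. A functor has \emph{amplitude} $[a,b]$ if it maps $\DD^{\geqslant0}$ to $\DD^{\geqslant a}$ and $\DD^{\leqslant0}$ to $\DD^{\leqslant b}$. ``Almost all'' means all but finitely many.

\subsection{Local duality}\label{local}

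Let $B$ be noetherian and connected graded, and put $H^i_\m=\varinjlim_n\Ext^i_B(B/B_{\geqslant n},-)$. For every bounded complex $M$ of graded modules there is an exact sequence, compatible with the action of $B$ (see \cite[Section 7]{AZ}),
\begin{equation}\label{eq:les}
\cdots\to H^i_\m(M)_n\to H^i(M)_n\to\Hom(\overline B(-n),\overline M[i])\to H^{i+1}_\m(M)_n\to\cdots
\end{equation}
The condition $\chi$ holds if and only if $H^i_\m(M)_n=0$ for $n\gg0$, for every $i$ and every finitely generated graded module $M$ (\cite[Corollary 3.6]{AZ}).

\begin{thm}[{\cite[Theorems 5.1 and 6.3, Proposition 8.2]{VdB}}]
Assume that, on both sides, $B$ satisfies $\chi$ and $H^i_\m=0$ for $i\gg0$. Then $B$ has a balanced dualising complex $\omega_B^\bullet$. It is rigid, and $\RHom_B(M,\omega_B^\bullet)\simeq\mathrm R\Gamma_\m(M)^*$ for every graded module $M$.
\end{thm}

\subsection{Vanishing and flops}\label{tools}

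A normal projective variety $Y$ with quotient singularities is $\mathbb Q$-factorial and Cohen-Macaulay, and its singularities are rational. The Kawamata-Viehweg theorem holds on it: if $\Delta$ is a Weil divisor such that $\Delta-K_Y$ is nef and big, then $H^i(Y,\OO(\Delta))=0$ for $i>0$ (\cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}).

Let $C\simeq\PP^1$ be a curve with normal bundle $\OO(-1)^2$ in the smooth locus of a threefold. The exceptional divisor of the blowup $f_0$ of $C$ is $\PP^1\times\PP^1$, with normal bundle $\OO(-1,-1)$. If $f_1$ contracts its other ruling, then $f_1f_0^{-1}$ is the \emph{Atiyah flop} of $C$. For an Atiyah flop of smooth projective threefolds, $\mathrm Rf_{1*}\mathrm Lf_0^*$ is an equivalence of bounded derived categories (\cite{BO}, see also \cite[Proposition 11.23]{Hu}).

\section{A threefold with a birational automorphism}\label{s:three}

\subsection{The map $\sigma$}\label{sigma}

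Consider the following birational involutions of $\mathbb A^3$,
\[
\pi(q,p,t)=(-q,\ s-q^2-p,\ -t-1),\qquad \rho(q,p,t)=(q-t/p,\ p,\ -t)\,.
\]
Let $\sigma=\rho\pi$. Thus $\pi\sigma\pi=\sigma^{-1}$, and $\sigma(q,p,t)=(\tilde q,\tilde p,\tilde t)$ where
\begin{equation}\label{eq:sigma}
\tilde t=t+1,\qquad \tilde p=s-q^2-p,\qquad \tilde q=\tilde t/\tilde p-q\,.
\end{equation}
This is a B\"acklund transformation of the second Painlev\'e equation, $s$ being the time variable.

\subsection{A projective model}\label{model}

The open set $X^\circ$ below is the family of Okamoto's spaces of initial conditions (\cite{Ok1}). That B\"acklund transformations act on it by flops is due to Saito and Umemura (\cite{SU}). A proof is given because a compactification on whose boundary $\sigma$ is regular is needed, including over $t=\infty$.

\begin{prop}
There is a normal projective compactification $X$ of $\mathbb A^3$ with quotient singularities, defined over $\mathbb Q(s)$, such that $t$ extends to a morphism $X\to\PP^1$ and the following holds.
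\begin{enumerate}
\item $X$ has a smooth open subset $X^\circ\supseteq\mathbb A^3$ whose complement, called the boundary, consists of two prime divisors $B_1,B_2$. The divisor of $dq\wedge dp\wedge dt$ is $K=-4B_1-7B_2$. The function $p$ extends to a morphism $X^\circ\to\PP^1$.
\item The closure $C_0$ of $\{p=t=0\}$ is a projective line in $X^\circ$, with coordinate $q$. The map $\pi$ is an automorphism of $X$. The map $\rho$ is an automorphism of $X\setminus C_0$ and is the Atiyah flop of $C_0$. Both maps preserve $B_1$ and $B_2$.
\item $(\sigma^*-1)^2=0$ on the class group of $X^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider $\PP(1,1,2)\times(\mathbb A^2\setminus0)$ with coordinates $([h:q:p],t,z)$. Let $\mathbb G_m$ act on $(h,q,p,t,z)$ with weights $(0,1,2,3,1)$. The maps
\[
\pi=([h:-q:sz^2h^2-q^2-p],\,-t-z^3,\,z),\qquad \rho=([h:q-th^3/p:p],\,-t,\,z)
\]
commute with this action, and they are those of \ref{sigma} when $h=z=1$. The first one is regular, and the second one is an automorphism of $\{p\neq0\}$. On $\{q\neq0\}$, use the coordinates $x=h/q$ and $y=p/q^2$. Let $\Sigma_1$ be the subscheme with ideal $(x^4,y-tx^3)$. Then $\Sigma_2=\pi(\Sigma_1)$ is disjoint from $\Sigma_1$ and has ideal $(x^4,g)$, where
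\[
g=sz^2x^2-1-y-(t+z^3)x^3\,.
\]
Let $Y$ be the blowup of $\Sigma_1\cup\Sigma_2$. Both $\mathbb G_m$ and $\pi$ act on $Y$.

\textbf{Step 1 - } The blowup of $\Sigma_1$ alone is covered by four open sets: $\{p\neq0\}$; $U_0=\{h\neq0\}$, on which $h$ is set to $1$; the chart $U_1$ with coordinates $x$ and $w=(y-tx^3)/x^4$; and the chart $V=\{x^4=y_1v\}$, where $y_1=y-tx^3$ and $v=1/w$.

Put $r=pq$ and $r'=pq-t$, so that $w=qr'$. Apart from the parameter $z$, the union $U_0\cup U_1$ is the total space of $\OO(-1)^2$ over the projective $q$-line. The fibre coordinates are $(p,r')$ on $U_0$ and $(r,w)=(qp,qr')$ on $U_1$. Contracting the zero section yields the cone $pw=rr'$, on which $\rho$ fixes $p,w$ and exchanges $r,r'$. Hence $\rho$ is the Atiyah flop of the zero section.

On $V$, the map $\rho$ fixes $v$, takes $x$ to $x+tv$, and takes $y_1$ to $(x+tv)^4/v$, which is regular. Hence it is an automorphism of $V$.

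\textbf{Step 2 - } The subscheme $\Sigma_2$ lies in $\{pq\neq0\}$, where $\rho$ multiplies $q$ by $1-tx^3/y$. Near $\Sigma_2$, therefore, $\rho$ preserves the ideal $(x^4)$ and acts modulo this ideal by $(x,y,t)\mapsto(x,y+2tx^3,-t)$. This substitution fixes $g$. Thus $\rho$ preserves $\Sigma_2$, and it acts regularly on $Y$ away from the zero section of Step 1. The latter lies in $\{t=0\}\subseteq\{z\neq0\}$.

\textbf{Step 3 - } Let $X=Y/\mathbb G_m$. It is glued from $Y|_{z=1}$ and $Y|_{t=1}/\mu_3$, and $t/z^3$ maps it to $\PP^1$. A power of a linearised line bundle on $Y$ which is ample over $\mathbb A^2\setminus0$ descends to a line bundle which is ample over $\PP^1$. Hence $X$ is projective. The singularities of $Y$ are transversally of type $A_1$ or $A_3$, so that $X$ has quotient singularities.

Let $X^\circ$ be the part of $U_0\cup U_1\cup\pi(U_1)$ where $z=1$. Its complement consists of the strict transform $B_1$ of $\{h=0\}$ and of $B_2=\{z=0\}$. This proves (2).

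The form $dq\wedge dp\wedge dt$ changes sign under $\pi$ and equals $-dx\wedge dw\wedge dt$ on $U_1$. Hence it has no zero or pole on $X^\circ$. The substitution $(q,p)=(1/x,y/x^2)$ shows a pole of order $4$ along $B_1$. Replacing $(q,p,t)$ by $(q/z,p/z^2,1/z^3)$ shows a pole of order $7$ along $B_2$. On $U_1$, one has $p=x(xw+t)$ and $p\circ\pi=s-x^{-2}-p$. This proves (1).

\textbf{Step 4 - } The class group of $X^\circ$ is generated by the components $\Theta_1=\{x=0\}\subseteq U_1$ and $\Theta_2=\pi(\Theta_1)$ of $X^\circ\setminus\mathbb A^3$. The map $\rho$ preserves $\Theta_2$, and it exchanges $\Theta_1=\{p=r'=0\}$ with $\Theta_0=\{p=r=0\}$. The divisor of $p$ is $\Theta_0+\Theta_1-2\Theta_2$. Consequently, both $\pi^*$ and $\rho^*$ act by $-1$ on the class of $\Theta_2-\Theta_1$ and trivially modulo this class. Whence (3).
\end{proof}

\subsection{The flopping curves}\label{curves}

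Let $C_{-1}=\pi(C_0)$. Then $\sigma$ is the Atiyah flop of $C_{-1}$, and it maps $X\setminus C_{-1}$ isomorphically onto $X\setminus C_0$. Since $\sigma$ adds $1$ to $t$, the formulae
\[
C_m=\sigma^m(C_0),\qquad C_{-1-m}=\sigma^{-m}(C_{-1})=\pi(C_m)\qquad(m\geqslant0)
\]
define projective lines $C_m\subseteq X^\circ\cap\{t=m\}$ for all $m\in\mathbb Z$. They are pairwise disjoint.

\section{Transversality of the flopping curves}\label{s:trans}

The objective of this section is to prove Proposition~\ref{prop1}. As $s$ is transcendental, it may be treated as a variable. The points of $C_n$ then have heights over function fields. These heights are shown to be too large for the points to lie on a fixed curve.

\subsection{Hankel determinants}\label{hankel}

Let $\partial$ be the derivation of $\mathbb Q[s,\varphi,\psi]$ such that $\partial s=1$, $\partial\varphi=\psi$ and $\partial\psi=s\varphi$. Put $\tau_0=1$ and $\tau_n=\det(\partial^{i+j}\varphi)_{0\leqslant i,j<n}$. This polynomial is homogeneous of degree $n$ in $(\varphi,\psi)$. The Desnanot-Jacobi identity reads
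\begin{equation}\label{eq:toda}
\tau_{n-1}\tau_{n+1}=\tau_n\,\partial^2\tau_n-(\partial\tau_n)^2\qquad(n\geqslant1)\,.
\end{equation}
Part (1) below is the classical description of the Airy solutions of the second Painlev\'e equation (see \cite{Ok2}).

\begin{lem}
\begin{enumerate}
\item For $n\geqslant1$, the morphism $p\circ\sigma^n\colon C_0\to\PP^1$ takes the point $q=\psi/\varphi$ to $\tau_{n-1}\tau_{n+1}/\tau_n^2$.
\item Over any field of characteristic zero, $\tau_n$ and $\tau_{n+1}$ have no common zero $(s,\varphi,\psi)$ such that $(\varphi,\psi)\neq(0,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Starting from $(q_0,p_0,0)=(\psi/\varphi,0,0)$, define $(q_n,p_n,n)$ by iterating \eqref{eq:sigma}. The equations
\[
\partial q_n=s-q_n^2-2p_n,\qquad \partial p_n=2p_nq_n-n
\]
hold for $n=0$. If they hold for $n$, then $\partial p_{n+1}=n+1-2q_np_{n+1}$. Hence $p_{n+1}\neq0$, so that $q_{n+1}$ is defined, and substitution gives the equations for $n+1$. Since $p_n(q_n+q_{n-1})=n$, they may be rewritten as
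\[
p_{n+1}=p_n+\partial q_n,\qquad q_{n+1}=q_n+\partial\log p_{n+1}\,.
\]
Using \eqref{eq:toda}, an induction now shows that $\tau_{n+1}\neq0$, that $p_n=\partial^2\log\tau_n$, and that $q_n=\partial\log(\tau_{n+1}/\tau_n)$. In particular, $p_n=\tau_{n-1}\tau_{n+1}/\tau_n^2$ for $n\geqslant1$.

(2) The equality $p_n(q_n+q_{n-1})=n$ becomes the polynomial identity
\[
\tau_{n-1}\,\partial\tau_{n+1}-\tau_{n+1}\,\partial\tau_{n-1}=n\tau_n^2\,.
\]
Assume that $\tau_n$ vanishes at the given point. Then $n\geqslant1$ and, by induction, $\tau_{n-1}$ does not vanish there. Neither does $\partial\tau_n$: it equals $\psi$ if $n=1$, and the last identity for $n-1$ applies if $n\geqslant2$. By \eqref{eq:toda}, neither does $\tau_{n+1}$.
\end{proof}

\subsection{An estimate at $s=\infty$}\label{infinity}

Let $\kappa$ be an algebraically closed field of characteristic zero over which $s$ is transcendental. Let $\mathbb K$ be the field of Puiseux series in $1/s$ over $\kappa$. For $f\in\mathbb K$, denote by $\deg f$ the leading exponent and by $f'$ the derivative in $s$. Note that $\deg f'\leqslant\deg f-1$. Solving the Riccati equation $c'=s-c^2$ term by term gives two solutions $c_\pm\in\mathbb K$ with leading terms $\pm s^{1/2}$. Given $a,b$ in a differential field extension of $\kappa(s)$, put
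\[
W=a(b'-sa)-b(a'-b),\qquad T_n=\tau_n(s,a,b)\,.
\]
Multiplying $(a,b)$ by any element $f$ multiplies $W$ by $f^2$. The use of such a differential polynomial to measure the distance to a solution goes back to Kolchin and Osgood (see \cite{Os}).

\begin{lem}
Let $a,b\in\mathbb K$ be such that $b\neq c_+a$ and $b\neq c_-a$. Then $W\neq0$ and, for every $n\geqslant1$,
\[
\max\bigl(\deg T_n^2,\ \deg T_{n-1}T_{n+1}\bigr)\geqslant n\deg W+\tfrac14(n^2-2n-3)\,.
\]
\end{lem}

\begin{proof}
\textbf{Step 1 - } Extend $\partial$ to $\mathbb K[\varphi,\psi]$. Define $\xi_\pm$ by $\varphi=\xi_++\xi_-$ and $\psi=c_+\xi_++c_-\xi_-$. Then $\partial\xi_\pm=c_\pm\xi_\pm$. Write $\tau_n=\sum_{l+m=n}\gamma_{l,m}\xi_+^l\xi_-^m$. This step computes $\deg\gamma_{l,m}$.

Define $\mathbb K$-linear forms $\Lambda_\pm$ on $\mathbb K[z]$ by $\partial^i\xi_\pm=\Lambda_\pm(z^i)\xi_\pm$. Then $\tau_n$ is the Hankel determinant of $\xi_+\Lambda_++\xi_-\Lambda_-$, and Heine's formula gives
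\[
l!\,m!\,\gamma_{l,m}=(\Lambda_+^{\otimes l}\otimes\Lambda_-^{\otimes m})\Bigl(\prod_{1\leqslant i<j\leqslant n}(z_i-z_j)^2\Bigr)\,.
\]
For either sign, the moments $\mu_i=\Lambda_\pm((z-c_\pm)^i)$ satisfy $\mu_0=1$, $\mu_1=0$ and $\mu_{i+1}=\mu_i'+ic_\pm'\mu_{i-1}$. Let $\varepsilon_\pm$ be a square root of $c_\pm'$; its degree is $-1/4$. By induction, $\mu_i/\varepsilon_\pm^i$ is the $i$-th moment of the standard Gaussian distribution, up to terms of negative degree.

Substitute $z_i=c_++\varepsilon_+\zeta_i$ for $i\leqslant l$ and $z_i=c_-+\varepsilon_-\zeta_i$ for $i>l$. The Gaussian mean of a squared Vandermonde determinant is a positive rational number. Hence, up to terms of lower degree, $\gamma_{l,m}$ is a nonzero rational multiple of $(c_+-c_-)^{2lm}\varepsilon_+^{l(l-1)}\varepsilon_-^{m(m-1)}$. Therefore
\[
\deg\gamma_{l,m}=lm-\tfrac14\bigl(l(l-1)+m(m-1)\bigr)=\tfrac18\bigl(n^2+2n-3(l-m)^2\bigr)\,.
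\]

\textbf{Step 2 - } Write $a=a_++a_-$ and $b=c_+a_++c_-a_-$. By assumption $a_+a_-\neq0$. A direct computation gives
\[
W=(c_--c_+)\,a_+a_-\,\bigl(c_+-c_-+a_-'/a_--a_+'/a_+\bigr)\,,
\]
so that $\deg W=1+\deg a_++\deg a_-$. Put $\lambda=\frac12(\deg a_+-\deg a_-)$. With $j=l-m$, the term $\gamma_{l,m}a_+^la_-^m$ of $T_i$ has degree
\[
\tfrac18(i^2-2i)+\tfrac i2\deg W+\bigl(\lambda j-\tfrac38j^2\bigr),\qquad j\in\{-i,-i+2,\ldots,i\}\,.
\]
The last bracket is strictly concave in $j$. Its maximum is at least $-3/8$, as seen from $j=0$ or $j=\pm1$. This maximum is attained twice only if $4\lambda/3$ is an integer whose parity differs from that of $i$. Hence there is a parity such that, for all $i$ of this parity, $T_i$ has a single dominant term and
\[
\deg T_i\geqslant\tfrac18(i^2-2i-3)+\tfrac i2\deg W\,.
\]
Apply this either to $i=n$ or to $i=n\pm1$.
\end{proof}

\subsection{A height inequality}\label{height}

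Let $F$ be a finite extension of $\kappa(s)$. The \emph{height} of a point of $\PP^1(F)$ is the degree of the corresponding map to $\PP^1$ from the smooth projective $\kappa$-curve with function field $F$.

\begin{lem}
Let $F$ have degree $d$ over $\kappa(s)$ and genus $g$. For $n\geqslant1$, the value of $p$ at any point of $C_n(F)$ has height at least
\[
\tfrac d4(n^2-2n-3)-n(2g-2+2d)\,.
\]
\end{lem}

\begin{proof}
First, $c'=s-c^2$ has no solution algebraic over $\kappa(s)$. Indeed, at any place over $s_0\in\kappa$, one of $c$ and $1/c$ is regular. The equation shows that all its derivatives in $s$ are regular too, so that it is a power series in $s-s_0$. Hence $\kappa(s,c)$ is unramified over the affine line, and $c\in\kappa(s)$. This is absurd because the equation forces $\deg c=1/2$.

The given point is the image under $\sigma^n$ of a point $q=b/a$ of $C_0(F)$, where $(a,b)\in F^2\setminus0$. Let $v$ be a place of $F$, with ramification index $e_v$ over $\kappa(s)$. Put
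\[
\nu_v=\min(\ord_vT_n^2,\ \ord_vT_{n-1}T_{n+1})\,.
\]
By \ref{hankel}, the height to be estimated is $-\sum_v\nu_v$.

If $v$ lies over $\infty$, then $-\ord_v=e_v\deg$ for an embedding of $F$ into $\mathbb K$. By the first paragraph, \ref{infinity} applies. Thus $W\neq0$ and
\[
\nu_v\leqslant n\ord_vW-\tfrac{e_v}4(n^2-2n-3)\,.
\]
If $v$ is finite, put $m_v=\min(\ord_va,\ord_vb)$. Then $\nu_v=2nm_v$ by \ref{hankel}, part (2). Rescaling $(a,b)$ shows that $\ord_vW\geqslant2m_v-(e_v-1)$. Hence
\[
\nu_v\leqslant n\ord_vW+n(e_v-1)\,.
\]
Now sum over all places, using $\sum_v\ord_vW=0$, $\sum_{v|\infty}e_v=d$ and the Riemann-Hurwitz formula $\sum_v(e_v-1)=2g-2+2d$.
\end{proof}

\subsection{Transversality}\label{trans}

The following result contains Proposition~\ref{prop1}.

\begin{prop}
\begin{enumerate}
\item A closed subset of $X$ of dimension at most $1$ meets only finitely many $C_m$.
\item A proper closed subset of $X$ contains only finitely many $C_m$.
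\item If $\FF$ is a coherent sheaf on $X$, then, for almost all $m$, one has $\mathcal Tor_i(\FF,\OO_{C_m})=0$ for all $i>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) It suffices to consider an integral curve $Z$ which meets $X^\circ$ and on which $t$ is not constant. Using $\pi$, it also suffices to consider the $C_n$ with $n\geqslant1$.

The curve $Z$ is defined over a finitely generated subfield of $\k$ containing $s$. Complete $s$ to a transcendence basis of this subfield, and let $\kappa\subseteq\k$ be the algebraic closure of the field generated by the other elements of the basis. Then $Z$ comes from an integral curve $Z_0$ over a finite extension $F_0$ of $\kappa(s)$. Choose a smooth projective $\kappa$-surface $S$ with function field $F_0(Z_0)$, on which $t$ and $p$ are morphisms to $\PP^1$, and which maps to the curve with function field $F_0$. The generic fibre of the last map is the normalisation of $Z_0$.

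Assume that $Z$ meets $C_n$. A point of the normalisation lying over $Z_0\cap C_n$ is the generic point of a component of the fibre $t^{-1}(n)\subseteq S$. It gives a point of $C_n(F)$, where $F$ is the function field of this component. By generic smoothness and Stein factorisation, the components of almost all fibres of $t$ are smooth and numerically equivalent to each other. Hence the degree of $F$ over $\kappa(s)$, its genus and the height of $p$ are bounded independently of $n$. By \ref{height}, $n$ is bounded.

(2) A general hyperplane section of the subset has dimension at most $1$, and it meets every $C_m$ contained in the subset.

(3) By the Auslander-Buchsbaum formula, the points of $X^\circ$ at which $\FF$ has projective dimension at least $i$ form a closed subset $S_i$ of codimension at least $i$. By (1) and (2), almost all $C_m$ avoid $S_2$ and are not contained in $S_1$. Near any point of such a curve, $\FF$ is the cokernel of an injection of free sheaves. Its restriction to $C_m$ is generically injective, and hence injective.
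\end{proof}

\section{The algebra $A$}\label{s:alg}

\subsection{The tower of blowups}\label{tower}

Let $f_0\colon X_1\to X$ be the blowup of $C_{-1}$. Then $f_1=\sigma f_0$ is the blowup of $C_0$. Let $X_0=X$, and let $X_n$ be the fibre product of $n$ copies of $X_1$, formed along $f_1$ and $f_0$. It has birational projections $f_0,\ldots,f_n\colon X_n\to X$ such that $f_{i+1}=\sigma f_i$.

Since the curves $C_m$ are disjoint, $f_0$ is the blowup of $C_{-1}\cup\cdots\cup C_{-n}$ and $f_n$ is the blowup of $C_0\cup\cdots\cup C_{n-1}$. The exceptional divisors are
\[
E_j=f_j^{-1}(C_{-1})=f_{j+1}^{-1}(C_0)\qquad(0\leqslant j<n)\,.
\]
They are disjoint from each other and from the boundary. An \emph{exceptional divisor} will mean any finite linear combination of the $E_j$.

Divisors and complexes on $X_\ell$ are pulled back to $X_n$, for $n\geqslant\ell$, along the projection to the first $\ell$ factors and without change of notation. The pullback of complexes is the derived one. It does not change their cohomology spaces, by the projection formula. If $B$ is a divisor supported on the boundary, then $f_i^*B=B$ for all $i$. Note that $K_{X_n}=K+\sum_{j<n}E_j$.

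The map $(f_j,f_{j+1})$ identifies $E_j$ with $C_{-1}\times C_0$. Accordingly, a divisor has a \emph{first degree} and a \emph{second degree} on $E_j$. The divisor $-E_j$ has bidegree $(1,1)$. The pullback under $f_i$ of an ample divisor has bidegree $(e,0)$ if $i\leqslant j$ and $(0,e)$ if $i>j$, for some $e>0$.

\subsection{Definition of $A$}\label{defA}

Fix a very ample Cartier divisor $L$ on $X$ such that $\pi^*L=L$, such that $L-2K$ is ample, and such that $f_0^*L-2E_0$ is ample on $X_1$. Any sufficiently large multiple of a $\pi$-invariant ample Cartier divisor will do. Put
\[
L_i=f_i^*L,\qquad D_n=L_0+\cdots+L_{n-1}\,.
\]
For $n\geqslant1$, the divisor $D_n-2\sum_{j<n}E_j=\sum_{j<n}(L_j-2E_j)$ is nef and big. Identify $\k(X_n)$ with $\k(X)=\k(q,p,t)$ by means of $f_0$. Write $\k(X)\sharp\k\mathbb Z=\bigoplus_n\k(X)u^n$, where $ug=(g\circ\sigma)u$.

\begin{defn}
Let $I\subseteq A$ be the following subspaces of $\k(X)\sharp\k\mathbb Z$,
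\[
A=\bigoplus_{n\geqslant0}H^0(X_n,\OO(D_n))\,u^n,\qquad I=\bigoplus_{n\geqslant0}H^0(X_n,\OO(K+D_n))\,u^n\,.
\]
\end{defn}

Composition with $\sigma^n$ identifies the sections of $D_m$ with those of $D_{n+m}-D_n$. Hence $A$ is a connected graded domain and $I$ is a two-sided ideal.

\begin{lem}
There is a graded anti-automorphism of $A$ which preserves $I$. Moreover, $\dim A_n=O(n^9)$.
\end{lem}

\begin{proof}
Since $\pi\sigma\pi=\sigma^{-1}$, the formula $gu^n\mapsto(g\circ\pi\sigma^{n-1})u^n$ defines an anti-automorphism of the smash product. For $n\geqslant1$, the map $\pi\sigma^{n-1}$ lifts to an automorphism of $X_{n-1}$ which exchanges $L_i$ and $L_{n-1-i}$, and hence preserves $D_n$ and $K$. This proves the first assertion.

By \ref{model}, $(\sigma^*-1)^3=0$ on the class group of $X$. Therefore the class of $f_{0*}D_n=\sum_{i<n}\sigma^{*i}L$ is a combination of three fixed classes with coefficients $n$, $\binom n2$ and $\binom n3$. Hence $A_n$ embeds into $H^0(X,\OO(cn^3L))$ for some constant $c$.
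\end{proof}

\subsection{Vanishing theorems}

\subsubsection{}\label{positive}
The sequence $(D_n)$ is not ample in the usual sense, because its first degree on a fixed $E_j$ is eventually constant. The following lemma shows that nothing else goes wrong.

\begin{lem}
Let $\Delta$ be a $\mathbb Q$-divisor on $X_\ell$. There is an effective exceptional $\mathbb Q$-divisor $G$ such that $\Delta+\frac12D_n-G$ is nef on $X_n$ for all $n\gg0$.
\end{lem}

\begin{proof}
Let $i\geqslant1$. By \ref{model}, part (3), the divisor $f_{0*}(L_0-2L_i+L_{2i})=(\sigma^{*i}-1)^2L$ is linearly equivalent to a divisor $B^{(i)}$ supported on the boundary. Hence
\[
L_0-2L_i+L_{2i}\sim B^{(i)}-G^{(i)}
\]
for some exceptional divisor $G^{(i)}$ on $X_{2i}$. Both degrees of the left-hand side on $E_j$ equal the coefficient of $E_j$ in $G^{(i)}$. If $j<i$, then the first degree is that of $L_0$. If $j\geqslant i$, then the second degree is that of $L_{2i}$. Thus $G^{(i)}$ is effective.

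Given $r\geqslant1$, let $B$ and $G'$ be the sums of the $B^{(i)}$ and of the $G^{(i)}$ for $1\leqslant i\leqslant r$. For $n>2r$,
\[
3D_n-rL_0-G'\sim2\Bigl(D_n-\sum_{i=1}^rL_i\Bigr)+\sum_{i=1}^rL_{2i}+\sum_{i<n}f_i^*\bigl(L-\tfrac1nB\bigr)\,.
\]
This is nef for $n\gg0$, because $L-\frac1nB$ is then ample.

Finally, $cL_0-\sum_{j<\ell}E_j$ is ample on $X_\ell$ for $c\gg0$. Hence $\Delta+mL_0-G''$ is ample on $X_\ell$ for some $m\geqslant1$ and some effective exceptional $G''$. Take $r=6m$ and $G=G''+\frac16G'$.
\end{proof}

\subsubsection{}\label{vanish}
Given a Cartier divisor $\Delta$ on $X_\ell$, let $\delta_j(\Delta)$ be the first degree of $\Delta+D_n$ on $E_j$, for any $n>j$. It does not depend on $n$.

\begin{prop}
Let $i>0$.
\begin{enumerate}
\item $H^i(X_n,\OO(D_n))=0$ for $n\geqslant0$, and $H^i(X_n,\OO(K+D_n))=0$ for $n\geqslant1$.
\item If $\delta_j(\Delta)\geqslant0$ for all $j$, then $H^i(X_n,\OO(\Delta+D_n))=0$ for $n\gg0$.
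\item Let $\FF\in\DD^b(X_\ell)$ lie in $\DD^{\leqslant0}$. There is an effective exceptional divisor $G$ such that $H^i(X_n,\FF(D_n-G))=0$ for $n\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $n=0$, use that $X$ is rational and has rational singularities. For $n\geqslant1$, subtracting $K_{X_n}$ from either divisor leaves the sum of $\frac12(D_n-2\sum E_j)$ and of one of the nef divisors $\frac12D_n-K$ and $\frac12D_n$. Hence \ref{tools} applies.

(2) Write
\[
\Delta+D_n-K_{X_n}=\bigl(\Delta-K+\tfrac12D_n\bigr)+\tfrac12\Bigl(D_n-2\sum_{j<n}E_j\Bigr)\,.
\]
By \ref{positive}, for $n\gg0$ this is the sum of a nef and big divisor and of a fixed effective exceptional $\mathbb Q$-divisor $G$. It is therefore big, and nonnegative on the curves not contained in $G$. On each component $E_j$ of $G$, its first degree is $\delta_j(\Delta)+1$ and its second degree tends to infinity with $n$. Thus it is nef for $n\gg0$, and \ref{tools} applies.

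(3) Represent $\FF$ by a complex of finite sums of line bundles in nonpositive degrees. As $\dim X_n=3$, it suffices to treat the finitely many line bundles $\OO(\Delta)$ occurring in degrees $-2,-1,0$. By \ref{positive}, $\delta_j(\Delta)\geqslant0$ for almost all $j$. Subtracting $E_j$ from $\Delta$ adds $1$ to $\delta_j$ and leaves the other numbers unchanged. Hence (2) applies to all the divisors $\Delta-G$ when $G$ is large enough.
\end{proof}

\subsection{Cohomology modules}\label{cohmod}

For $\FF\in\DD^b(X_\ell)$, multiplication of sections makes
\[
\mathbf H^i(\FF)=\bigoplus_{n\geqslant0}H^i(X_{\max(\ell,n)},\FF(D_n))
\]
a graded $A$-module. Its components are finite dimensional. Hence, whether it is noetherian as a graded module only depends on its components of large degree.

\begin{lem}
The graded module $\mathbf H^i(\FF)$ is noetherian in the following cases:
\begin{enumerate}
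\item $\FF$ is a line bundle on some $E_j$ and $i$ is arbitrary;
\item $\FF$ is a coherent sheaf on some $X_\ell$ and $i>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $n>j$, the bidegree of $\FF(D_n)$ is $(a,b_n)$, where $a$ is constant and $b_n$ increases strictly. By the K\"unneth formula, $\mathbf H^i(\FF)$ agrees in large degrees with a finite sum of copies of $Q=\bigoplus_{n>j}H^0(\PP^1,\OO(b_n))$.

Fix $n>j$. The divisor $\Delta=-D_n-E_j$ satisfies the hypothesis of \ref{vanish}, part (2). Hence the restriction map
\[
A_m=H^0(X_{n+m},\OO(D_{n+m}-D_n))\longrightarrow H^0(\PP^1,\OO(b_{n+m}-b_n))\,,
\]
through which $A_m$ acts on $Q_n$, is onto for $m\gg0$.

Let $Q'$ be a nonzero graded submodule of $Q$. Since $L$ is globally generated, the base divisors of the linear systems $Q'_n$ decrease. They are thus all equal to one divisor $Z$ from some degree $n_0$ on. For $e\gg0$, multiplication maps $Q'_{n_0}\otimes H^0(\OO(e))$ onto $H^0(\OO(b_{n_0}+e)(-Z))$. Therefore $Q'_{n_0}A_m=Q'_{n_0+m}$ for $m\gg0$, and $Q'$ is finitely generated.

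(2) If $\FF$ is a line bundle, choose $G$ as in \ref{vanish}, part (3). In large degrees, $\mathbf H^i(\FF)$ embeds into $\mathbf H^i(\FF|_G)$. The sheaf $\FF|_G$ has a finite filtration whose factors are line bundles on the $E_j$, so that (1) applies.

In general, take an exact sequence $0\to\FF'\to\mathcal P\to\FF\to0$ in which $\mathcal P$ is a finite sum of line bundles. Then $\mathbf H^i(\mathcal P)\to\mathbf H^i(\FF)\to\mathbf H^{i+1}(\FF')$ is exact. Since $\mathbf H^i$ vanishes on sheaves for $i>3$, descending induction on $i$ finishes the proof.
\end{proof}

\subsection{The noetherian property}\label{noeth}

\begin{thm}
The algebra $A$ is noetherian on both sides and has finite Gelfand-Kirillov dimension.
\end{thm}

\begin{proof}
In view of \ref{defA}, it suffices to prove that every graded right ideal $J$ is finitely generated. Let $\JJ_n\subseteq\OO_{X_n}$ be the image of $J_n\otimes\OO(-D_n)$. Since $L$ is globally generated, $\JJ_n\OO_{X_{n+1}}\subseteq\JJ_{n+1}$.

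\textbf{Step 1 - } Consider the ideal of $\OO_X$ formed by the functions which lie in $\JJ_n$ away from $C_{-1}\cup\cdots\cup C_{-n}$. These coherent ideals increase with $n$. Hence they all equal one ideal $\JJ$ from some index $\ell$ on. By \ref{trans}, after increasing $\ell$, the sheaf $\OO_X/\JJ$ is Tor-independent of $\OO_{C_{-1-j}}$ for every $j\geqslant\ell$.

Let $\ell\leqslant j<n$. Since $E_j\to C_{-1-j}$ is flat, the derived restriction of $\mathrm Lf_0^*(\OO_X/\JJ)$ to $E_j$ is concentrated in degree $0$. Hence a local equation of $E_j$ acts injectively on $f_0^*(\OO_X/\JJ)$ and surjectively on the higher derived pullbacks. By Nakayama's lemma, the latter vanish near $E_j$. Now, near $E_j$, the ideal $\JJ_n$ contains $\JJ_\ell\OO_{X_n}=\JJ\OO_{X_n}$ and agrees with it away from $E_j$. Therefore, near $E_j$, it equals $\JJ\OO_{X_n}$, which is also the derived pullback of $\JJ$.

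It follows that, for $n\geqslant\ell$, the ideal $\JJ_n$ is the derived pullback of a coherent ideal of $\OO_{X_\ell}$. These ideals increase with $n$. Consequently, there is $r$ such that $\JJ_n$ is the derived pullback of $\JJ_r$ for all $n\geqslant r$.

\textbf{Step 2 - } Let $\mathcal K$ be the kernel of the surjection $J_r\otimes\OO(-D_r)\to\JJ_r$ on $X_r$. By Step 1, there is an exact sequence for $n\geqslant r$, compatible with the action of $A$,
\[
J_r\otimes A_{n-r}\to H^0(X_n,\JJ_n(D_n))\to\mathbf H^1(\mathcal K)_n\,.
\]
The middle term contains $J_n$. Hence $J_{\geqslant r}/J_rA$ embeds into $\mathbf H^1(\mathcal K)$, which is noetherian by \ref{cohmod}. Thus $J$ is finitely generated.
\end{proof}

\section{The dualising complex of $A$}\label{s:dual}

This section expresses local cohomology over $A$ in terms of an autoequivalence $\Phi$ of $\DD^b(X)$. The strategy is that of \cite{AZ}, except that $\Phi$ does not preserve the category of coherent sheaves.

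\subsection{Two functors}\label{functors}

\subsubsection{}
Let $\Phi(\FF)=\mathrm Rf_{1*}((\mathrm Lf_0^*\FF)(L_0))$, where $f_0,f_1\colon X_1\to X$.

\begin{lem}
The functor $\Phi$ is an autoequivalence of $\DD^b(X)$. For $n\geqslant0$, in terms of $X_n$,
\begin{equation}\label{eq:powers}
\Phi^n\FF\simeq\mathrm Rf_{n*}\bigl((\mathrm Lf_0^*\FF)(D_n)\bigr),\qquad
\Phi^{-n}\FF\simeq\mathrm Rf_{0*}\Bigl((\mathrm Lf_n^*\FF)\Bigl(\sum_{j<n}E_j-D_n\Bigr)\Bigr)\,.
\end{equation}
Every power of $\Phi$ has amplitude $[-1,1]$.
\end{lem}

\begin{proof}
For the blowup of a smooth curve in the smooth locus of a threefold, $\mathrm Lf^*$ has amplitude $[-1,0]$, $\mathrm Rf_*$ has amplitude $[0,1]$, and the relative dualising sheaf is given by the exceptional divisor. The fibre products of \ref{tower} are Tor-independent, since they involve blowups with disjoint centres. Hence base change gives the first formula. By Grothendieck duality, the second formula defines the right adjoint of $\Phi^n$.

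There remains to check that the unit and the counit are invertible for $n=1$. This is clear away from the flopping curves. Over $X^\circ$, nothing changes if the singularities of the source and of the target of $\sigma$ are resolved, compatibly with $\sigma$, by blowups supported on the boundary. Hence the theorem of Bondal and Orlov (\ref{tools}) applies there.
\end{proof}

\subsubsection{}
The sum $\mathcal B=\bigoplus_{n\geqslant0}f_{0*}\OO_{X_n}(D_n)\,u^n$ is a sheaf of graded $(\OO_X,A)$-bimodules. The higher direct images of $\OO(D_n)$ under $f_0$ vanish because its second degrees are nonnegative. Define an exact functor
\[
\Gamma\colon\DD^b(X)\to\DD^b(\Gr A),\qquad \Gamma\FF=\mathrm R\Gamma(X,\FF\otimes^{\mathrm L}\mathcal B)\,.
\]
Then $H^i(\Gamma\FF)=\mathbf H^i(\FF)=\bigoplus_{n\geqslant0}H^i(X,\Phi^n\FF)$. The functor $\Gamma$ has amplitude $[-1,3]$, and $\Gamma\OO_X=A$ by \ref{vanish}. Moreover, there is a natural isomorphism
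\begin{equation}\label{eq:shift}
\Gamma(\Phi\FF)\simeq(\Gamma\FF)_{\geqslant1}(1)\,.
\end{equation}
Indeed, base change shows that $\mathcal B_{\geqslant1}(1)\simeq\mathrm Rf_{0*}((\mathrm Lf_1^*\mathcal B)(L_0))$ as sheaves of bimodules. By the projection formula, both sides of \eqref{eq:shift} are then isomorphic to $\mathrm R\Gamma(X_1,(\mathrm Lf_0^*\FF\otimes^{\mathrm L}\mathrm Lf_1^*\mathcal B)(L_0))$.

\subsection{Comparison of the derived categories}

\subsubsection{}\label{detect}
The functor $\Gamma$ detects cohomology sheaves, up to a bounded error on their degrees.

\begin{lem}
Let $\FF\in\DD^b(X)$ and $i\in\mathbb Z$. If $\mathbf H^j(\FF)$ is finite dimensional whenever $|j-i|\leqslant4$, then $\HH^i(\FF)=0$.
\end{lem}

\begin{proof}
\textbf{Step 1 - } Assume that the support of $\HH^j(\FF)$ contains a closed point $x$ lying on no $C_m$. Choose a morphism $\tau_{\leqslant j}\FF\to\OO_x[-j]$ which is onto on $\HH^j$. Its cocone lies in $\DD^{\leqslant j}$. By \ref{vanish}, part (3), there is an effective exceptional $G$ such that, for $n\gg0$, some class in $H^j(X_n,(\tau_{\leqslant j}\FF)(D_n-G))$ has a nonzero image in $\OO_x$. The image of this class in $H^j(X_n,\FF(D_n))$ has a nonzero germ at $x$. Thus $\mathbf H^j(\FF)$ is infinite dimensional.

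\textbf{Step 2 - } Let $\mathcal T=\tau_{\geqslant i-4}\tau_{\leqslant i+4}\FF$. By Step 1, every closed point of its support lies on some $C_m$. By \ref{trans}, this support is contained in finitely many $C_m$. In view of the amplitude of $\Gamma$, one has $\mathbf H^j(\mathcal T)\simeq\mathbf H^j(\FF)$ for $|j-i|\leqslant1$.

The functor $\Phi$ takes complexes supported on $C_m$ to complexes supported on $C_{m+1}$. Hence, for large $r$, the complex $\mathcal T'=\Phi^r\mathcal T$ is supported on finitely many $C_m$ with $m\geqslant0$. Near these curves $f_0\colon X_n\to X$ is an isomorphism, and on them the degree of $D_n$ tends to infinity. Filtering the sheaves $\HH^j(\mathcal T')$ by sheaves on projective lines shows that, for $n\gg0$,
\[
\mathbf H^j(\mathcal T')_n=H^0(X_n,\HH^j(\mathcal T')(D_n))\,,
\]
and that this space is nonzero unless $\HH^j(\mathcal T')=0$. Therefore $\HH^j(\mathcal T')=0$ for $|j-i|\leqslant1$. Since $\Phi^{-r}$ has amplitude $[-1,1]$, it follows that $\HH^i(\FF)=\HH^i(\mathcal T)=0$.
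\end{proof}

\subsubsection{}\label{adjoint}
The next lemma provides a partial left adjoint of $\Gamma$.

\begin{lem}
Let $P$ be a bounded complex of finitely generated graded free $A$-modules with generators in nonnegative degrees. There exist $\FF_P\in\DD^b(X)$ and $\eta\colon P\to\Gamma\FF_P$ such that
\begin{itemize}
\item $\eta$ is a quasi-isomorphism in all large internal degrees,
\item $\eta$ induces a bijection $\Hom(\FF_P,\GG)\to\Hom(P,\Gamma\GG)$ for every $\GG\in\DD^b(X)$.
\end{itemize}
\end{lem}

\begin{proof}
For $P=A(-d)$ with $d\geqslant0$, take $\FF_P=\Phi^{-d}\OO_X$, and let $\eta$ be given by the isomorphism $A(-d)\simeq(\Gamma\FF_P)_{\geqslant d}$ which results from \eqref{eq:shift}. Both morphism spaces then identify with $H^0(X,\Phi^d\GG)$.

The complexes for which the conclusion holds are stable under suspension and its inverse. They are also stable under cones. Indeed, by the second property, a morphism $P\to P'$ induces a morphism $\FF_P\to\FF_{P'}$ compatible with the maps $\eta$. Complete the resulting square to a morphism of triangles and apply the five lemma.
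\end{proof}

\subsubsection{}\label{compare}
Let $\overline\Gamma$ be the composite of $\Gamma$ with the functor to $\DD^b(\QGr A)$. By \eqref{eq:shift}, it intertwines $\Phi$ with the shift $(1)$.

\begin{prop}
\begin{enumerate}
\item $H^i_\m(\Gamma\GG)_n=0$ for all $\GG\in\DD^b(X)$, $i\in\mathbb Z$ and $n\geqslant0$.
\item For all $\GG\in\DD^b(X)$ and $i,n\in\mathbb Z$, the functor $\overline\Gamma$ induces a bijection
\[
H^i(X,\Phi^n\GG)=\Hom(\Phi^{-n}\OO_X,\GG[i])\longrightarrow\Hom(\overline A(-n),\overline\Gamma\GG[i])\,.
\]
\item For every finitely generated graded module $M$ there is $\FF\in\DD^b(X)$, with cohomology in degrees $-4,\ldots,4$, such that $(\Gamma\FF)_{\geqslant n}\simeq M_{\geqslant n}$ for $n\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $d\geqslant0$. Let $P$ be the part in cohomological degrees $\geqslant-r$ of the minimal free resolution of $\k(-d)$. Its terms are finitely generated by \ref{noeth}. For $j>-r$, the module $H^j(P)$ is finite dimensional, and hence so is $\mathbf H^j(\FF_P)$. By \ref{detect}, $\FF_P\in\DD^{\leqslant4-r}$. Given $\GG$ and $i$, taking $r$ large yields
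\[
\Hom(\k(-d),\Gamma\GG[i])\simeq\Hom(P,\Gamma\GG[i])\simeq\Hom(\FF_P,\GG[i])=0\,.
\]
For $n\geqslant0$, each module $(A/A_{\geqslant m})(-n)$ is an iterated extension of such modules $\k(-d)$. Whence (1).

(2) The case $n=0$ follows from (1) and \eqref{eq:les}. The general case follows by applying it to $\Phi^n\GG$.

(3) One may assume that $M=M_{\geqslant0}$. Let $P$ be the part in degrees $\geqslant-13$ of its minimal free resolution. By \ref{detect}, $\HH^j(\FF_P)=0$ for $j>4$ and for $-9<j<-4$. Put $\FF=\tau_{\geqslant-4}\FF_P$. Then $\Gamma\FF\in\DD^{\geqslant-5}$ and $\Gamma(\tau_{<-4}\FF_P)\in\DD^{\leqslant-6}$. Hence $\Gamma\FF\simeq\tau_{\geqslant-5}\Gamma\FF_P$, which agrees with $\tau_{\geqslant-5}P\simeq M$ in large internal degrees.
\end{proof}

\subsection{The dualising complex}\label{dual}

\begin{thm}
The algebra $A$ satisfies $\chi$ on both sides and has a balanced dualising complex $\omega_A^\bullet$. As a complex of graded right modules, $\omega_A^\bullet\simeq I[4]$.
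\end{thm}

\begin{proof}
Let $M$ be a finitely generated graded module and let $\FF$ be as in \ref{compare}, part (3). Then $\Hom(\overline A(-n),\overline M[i])\simeq H^i(X,\Phi^n\FF)$ for all $n\in\mathbb Z$. This vanishes for $i>8$, because $\Phi^n\FF\in\DD^{\leqslant5}$. For $n\gg0$, it vanishes for all $i\neq0$ and has the same dimension as $M_n$ for $i=0$. Since $H^0_\m(M)$ is finite dimensional, \eqref{eq:les} shows that $H^i_\m(M)=0$ for $i>9$ and that $H^i_\m(M)_n=0$ for all $i$ and $n\gg0$. The same holds for left modules by \ref{defA}. Thus the theorem in \ref{local} applies.

Let $\omega_X=\OO(K)$. By \ref{vanish}, part (1), $\overline\Gamma\omega_X\simeq\overline I$, so that
\[
\Hom(\overline A(n),\overline I[i])\simeq\Hom(\Phi^n\OO_X,\omega_X[i])\qquad(n\in\mathbb Z)\,.
\]
If $n<0$, then this space is $I_{-n}$ for $i=0$ and is zero otherwise. If $n\geqslant0$, then Serre duality on $X$ makes it dual to $H^{3-i}(X,\Phi^n\OO_X)$, which is $A_n$ for $i=3$ and is zero otherwise. Since $I$ is torsion-free, \eqref{eq:les} gives $H^i_\m(I)=0$ for $i\neq4$ and $H^4_\m(I)_{>0}=0$.

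For $n\geqslant0$, the functor $\overline\Gamma$ identifies the action $H^4_\m(I)_{-n}\times A_n\to H^4_\m(I)_0$ with the composition
\[
\Hom(\Phi^n\OO_X,\omega_X[3])\times\Hom(\OO_X,\Phi^n\OO_X)\to H^3(X,\omega_X)=\k\,.
\]
This pairing is perfect. Hence $H^4_\m(I)\simeq A^*$ as right modules. By local duality, $\RHom_A(I,\omega_A^\bullet)\simeq A[4]$ as complexes of left modules. Dualising once more gives $I\simeq\omega_A^\bullet[-4]$.
\end{proof}

\section{Applications to Artin-Schelter algebras}\label{s:appl}

\subsection{The modules of a flopping curve}\label{modules}

An inclusion $\OO_{C_0}(-1)\subseteq\OO_{C_0}$ induces an inclusion of graded $A$-modules
\[
N'=\mathbf H^0(\OO_{C_0}(-1))\ \subseteq\ N=\mathbf H^0(\OO_{C_0})\,.
\]
Up to truncation and shift, these are the modules $\mathbf H^0$ of line bundles on $E_0$. Hence they are finitely generated (\ref{cohmod}). The following result completes the proof of Theorem~\ref{thm2}.

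\begin{prop}
$H^i_\m(N)\neq0$ if and only if $i=1$, and $H^i_\m(N')\neq0$ if and only if $i=3$. Consequently, $\omega_A^\bullet$ does not have the Auslander property.
\end{prop}

\begin{proof}
Let $a\in\{0,-1\}$ and $\GG=\OO_{C_0}(a)$. Line bundles of degree at least $-1$ on $\PP^1$ have no higher cohomology. Hence $\Gamma\GG$ is the module $N$ or $N'$, respectively. By \ref{compare} and \eqref{eq:les}, $H^i_\m(\Gamma\GG)$ lives in negative degrees, and its component of degree $-n$ is $H^{i-1}(X,\Phi^{-n}\GG)$ for $n\geqslant1$.

This space is computed with \eqref{eq:powers}. The complex $\mathrm Lf_n^*\GG$ has two cohomology sheaves, both of which are line bundles on $E_{n-1}$ (see \cite[Proposition 11.12]{Hu}). In degree $0$ it has $\OO(0,a)$. In degree $-1$ it has the tensor product of $\OO(0,a)$ with the kernel of the surjection of conormal bundles $\OO(0,1)^2\to\OO(1,1)$, that is, $\OO(-1,a+1)$.

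On $E_{n-1}$, the divisor $\sum_{j<n}E_j-D_n$ has bidegree $(-1-d_n,-1)$, where $d_n=L\cdot(C_{-1}+\cdots+C_{-n})>0$. After twisting by it, the two cohomology sheaves become
\[
\HH^0=\OO(-1-d_n,\,a-1),\qquad \HH^{-1}=\OO(-2-d_n,\,a)\,.
\]
If $a=0$, then $\HH^0$ is acyclic and $\HH^{-1}$ only has an $H^1$. Hence $H^*(X,\Phi^{-n}\GG)$ lies in degree $0$ and has dimension $d_n+1$. If $a=-1$, then $\HH^{-1}$ is acyclic and $\HH^0$ only has an $H^2$. Hence $H^*(X,\Phi^{-n}\GG)$ lies in degree $2$ and has dimension $d_n$. This proves the first assertion.

By local duality, $\RHom_A(N,\omega_A^\bullet)$ is a finitely generated left module $M$ placed in degree $-1$. By biduality, $N\simeq\Ext^{-1}_{A^{\mathrm{op}}}(M,\omega_A^\bullet)$. However, its submodule $N'$ satisfies $\Ext^{-3}_A(N',\omega_A^\bullet)\neq0$.
\end{proof}

\subsection{An Artin-Schelter Gorenstein domain}\label{gor}

The trivial extension of a Cohen-Macaulay algebra by its canonical module is Gorenstein (see \cite{Jo} for connected graded algebras). Here the canonical module is an ideal, and so the trivial extension is a quotient of a domain. Let $\theta$ be a central variable of degree $1$, and define
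\[
R=A[\theta^2]\oplus I[\theta^2]\,\theta\ \subseteq\ A[\theta]\,.
\]
Setting $\theta=0$ gives a surjection $R\to A$, through which $A$-modules are viewed as $R$-modules.

\begin{proof}[Proof of Theorem~\ref{thm1}]
The algebra $R$ is a connected graded domain. It is finite over $A[\theta^2]$ on both sides. Hence it is noetherian and has finite Gelfand-Kirillov dimension. By \ref{defA}, it is isomorphic to its opposite algebra, so that it suffices to consider right modules.

Let $\overline R=R/\theta^2R=A\oplus I\theta$, in which $(I\theta)^2=0$. Let $\epsilon\colon\overline R\to I\theta$ be the projection. By \ref{dual}, $\RHom_A(I,I)\simeq A$ as complexes of graded vector spaces. Left multiplication $A\to\operatorname{End}_A(I)$ is injective since $A$ is a domain, and hence bijective by comparing dimensions. It follows that $\Ext^{i}_A(\overline R,I)=0$ for $i>0$ and that
\[
\overline R\to\Hom_A(\overline R,I\theta),\qquad r\mapsto\epsilon(r\,\cdot)
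\]
is an isomorphism of graded right $\overline R$-modules. By adjunction, $\RHom_{\overline R}(M,\overline R)\simeq\RHom_A(M,I)(-1)$ for every graded $\overline R$-module $M$. Since $\theta^2$ is central and regular of degree $2$, Rees' lemma and \ref{dual} yield isomorphisms of graded vector spaces
\begin{equation}\label{eq:ext}
\Ext^i_R(M,R)\simeq\Ext^{i-1}_{\overline R}(M,\overline R)(2)\simeq H^{5-i}_\m(M)^*(1)\,,
\end{equation}
where local cohomology is taken over $A$. In particular, $\Ext^i_R(\k,R)$ is $\k(1)$ for $i=5$ and is zero otherwise.

By \eqref{eq:ext}, $\Ext^i_R(M,R)=0$ for $i>5$ if the graded module $M$ is killed by a power of $\theta^2$. If $M$ is finitely generated and $\theta^2$ acts injectively on it, then $\theta^2$ acts surjectively on $\Ext^i_R(M,R)$ for $i\geqslant5$, and this module is zero by Nakayama's lemma. Hence the graded injective dimension of $R$ is $5$. So is the ungraded one (see \cite[Section 3]{Le}). This proves (1).

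Part (2) follows from \eqref{eq:ext} and \ref{modules}. By biduality, $N\simeq\Ext^4_{R^{\mathrm{op}}}(\Ext^4_R(N,R),R)$, whereas $\Ext^2_R(N',R)\neq0$. Thus $R$ is not Auslander-Gorenstein.
\end{proof}

\begin{rem}
If $R$ had finite global dimension, then the minimal resolution of $\k$ would place $\Ext^5_R(\k,R)$ in degree at most $-5$. It lies in degree $-1$. Hence $R$ is not Artin-Schelter regular.
\end{rem}

\subsection{Point modules and base change}\label{cons}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The quotient $P=N/N'$ is $\mathbf H^0(\OO_x)$ for a point $x\in C_0$. It is one dimensional in each nonnegative degree, and it is cyclic because $L$ is globally generated. Thus it is a point module. By \ref{modules}, $H^2_\m(P)\simeq H^3_\m(N')\neq0$ over $A$. The same holds over $R$, by \eqref{eq:ext} and local duality over $R$.

Since $A$ is a quotient of $R$, there only remains to prove that $A$ is not strongly noetherian. Assume that it is, and let $U=\mathbb A^3\subseteq X$. By \cite[Theorem 0.1]{ASZ}, every finitely generated $\OO(U)\otimes A$-module is then flat over a nonempty open subset of $U$. Apply this to the cyclic module
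\[
\bigoplus_{n\geqslant0}\OO(U)A_n\ \subseteq\ \k(X)\sharp\k\mathbb Z\,.
\]
By \ref{trans}, the resulting open subset contains a point $x$ of some $C_{-1-j}$ with $j\geqslant0$. Let $n\geqslant j+2$. The fractional ideal $\OO(U)A_nu^{-n}$ is flat, and hence invertible, at $x$. As it generates $\OO(D_n)$ on $X_n$, this line bundle is trivial on $f_0^{-1}(x)$. This is absurd, because the second degree of $D_n$ on $E_j$ is positive.
\end{proof}

\section*{Index of notation}

\begin{center}
\small
\begin{tabular}{lll}
\hline
Symbol & Meaning & Location\\
\hline
$\k$, $s$ & base field, fixed transcendental element & Introduction\\
$H^i_\m$, $\omega_B^\bullet$ & local cohomology, balanced dualising complex & \ref{local}\\
$\pi$, $\rho$, $\sigma$ & birational maps, $\sigma=\rho\pi$ & \ref{sigma}\\
$X$, $X^\circ$, $K$ & threefold, complement of the boundary, canonical divisor & \ref{model}\\
$C_m$ & flopping curves & \ref{curves}\\
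$\tau_n$ & Hankel determinants & \ref{hankel}\\
$X_n$, $f_i$, $E_j$ & blowups, projections, exceptional divisors & \ref{tower}\\
$L_i$, $D_n$ & $f_i^*L$ and $L_0+\cdots+L_{n-1}$ & \ref{defA}\\
$A$, $I$ & twisted coordinate ring and canonical ideal & \ref{defA}\\
$\mathbf H^i(\FF)$ & cohomology modules & \ref{cohmod}\\
$\Phi$, $\Gamma$ & autoequivalence, functor to graded modules & \ref{functors}\\
$N$, $N'$ & modules attached to $C_0$ & \ref{modules}\\
$R$ & Artin-Schelter Gorenstein domain & \ref{gor}\\
\hline
\end{tabular}
\end{center}

\end{document}
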